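# Coalescent hierarchies and continuum random trees of anomalous dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start from $n$ singletons and merge blocks of sizes $i$ and $j$ at rate $f(i)+f(j)$, where $f$ is increasing and regularly varying with index $\lambda\in(0,1)$. We prove that the tree of mergers, rescaled by $n^\beta$ times a slowly varying function, converges in the Gromov–Hausdorff–Prokhorov sense to a continuum random tree that depends only on $\lambda$. The limit has Hausdorff dimension $1/\beta>2$. The exponent $\beta$ is strictly smaller than $\lambda$ and is selected by a nonlinear eigenvalue problem. The discrete trees are exchangeable hierarchies that in general lack the Markov branching property.

*AMS subject classifications: 60G09, 60J80, 60J90.*

*Keywords: hierarchy, Marcus–Lushnikov process, continuum random tree, Smoluchowski's equation, renewal theory*

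## 1 Introduction

This paper establishes continuum tree limits for random hierarchies that are built by merging blocks at rates depending on their sizes. In contrast to hierarchies built by splitting, their scaling exponent cannot be read off from the definition of the model.

### 1.1 Motivating example: coalescent trees as random hierarchies

**Definition 1.** Let $f\colon\mathbb N\to(0,\infty)$. Start from the partition of $[n]=\{1,\ldots,n\}$ into singletons. Merge each pair of blocks $B,B'$ at rate $f(\#B)+f(\#B')$ until one block is left. The *coalescent hierarchy* $T_n$ is the set of all blocks that ever appear.

This is the Marcus–Lushnikov process with a sum kernel; see Aldous's survey [3]. We join each block to the two blocks that formed it, and we join $[n]$ to a root. Edges are segments of unit length, and the $n$ leaves carry the uniform probability measure. We write $T_n/b$ for this measured tree with distances divided by $b$.

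**Examples 2.**

(i) Constant $f$ gives the tree shape of Kingman's coalescent, whose height is of order $\log n$.

(ii) The choice $f(i)=i$ gives the additive coalescent. Here $T_n$ is the cut-tree of a uniform labelled tree [28], and $T_n/\sqrt n$ converges to the Brownian continuum random tree [4].

(iii) The trees in (i) and (ii) are *Markov branching*: given the split next to the root, the subtrees are independent copies of smaller trees of the same model. This is exceptional. Conditioning $T_5$ on the split $\{[4],\{5\}\}$ multiplies the odds that the tree on $[4]$ is balanced, relative to $T_4$, by
$$\frac{2f(2)}{2f(2)+f(1)}\Big/\frac{f(1)+f(3)}{2f(1)+f(3)}.$$
This equals one only if $2f(2)=f(1)+f(3)$. So the property fails for $f(i)=i^\lambda$ with $0<\lambda<1$.

### 1.2 Coalescent hierarchies and continuum random trees

By a *continuum random tree* (CRT) we mean, as in [2], a random compact rooted $\mathbb R$-tree with a diffuse probability measure on its leaves that charges the subtree above every non-leaf.

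Haas, Miermont, Pitman and Winkel [20] obtained CRT limits for exchangeable consistent Markov branching trees. Chen and Winkel [8], whose paper is our starting point, weakened exchangeability to restricted exchangeability. Further generality was reached in [19, 29]. In all these works subtrees are conditionally independent copies, and the scaling exponent is part of a regular variation hypothesis on the splitting rules. Neither feature is available for coalescent hierarchies. Our hypothesis concerns only the merger rates:
$$f\text{ is strictly increasing and regularly varying with index }\lambda\in(0,1).\tag{1}$$

**Theorem 3 (Invariance principle).** *For every $\lambda\in(0,1)$ there are a number $\beta=\beta(\lambda)$ with $0<\beta<\min\{\lambda,1/2\}$ and a CRT $\mathcal T_\lambda$ with the following property. For every $f$ satisfying* (1) *there is a slowly varying function $\ell$ such that*
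$$\frac{T_n}{n^\beta\ell(n)}\longrightarrow\mathcal T_\lambda\qquad\text{in distribution, in the rooted Gromov–Hausdorff–Prokhorov sense.}$$
*If $f(i)=i^\lambda$, then $\ell$ can be taken constant.*

**Theorem 4.** *Almost surely, the Hausdorff and Minkowski dimensions of $\mathcal T_\lambda$ equal $1/\beta$.*

Thus every index between those of Examples 2(i) and (ii) has a universal CRT limit, and none of these limits is Brownian. To our knowledge, no such limit was known for a Marcus–Lushnikov tree without the Markov branching property.

Two earlier results come closest. Jacquot [22] proved a law of large numbers for the merger trees of clusters of finite size. Fournier [14] constructed a coalescent with kernel comparable to $x^\lambda+y^\lambda$ that starts from infinitesimal masses. Neither concerns graph distances in $T_n$.

### 1.3 The exponent $\beta$ and Smoluchowski's equation

For a measure $c$ on $(0,\infty)$ and $q>0$, put $M_p(c)=\int x^p\,c(dx)$ and
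$$\phi(q)=\int(1-e^{-qx})\,c(dx),\qquad h(q)=\int x^\lambda e^{-qx}\,c(dx),\qquad H(q)=\frac{q\phi'(q)}{\phi(q)}.$$

**Definition 5.** A *profile* is a measure $\nu$ with $M_1(\nu)=1$ and $M_\lambda(\nu)+M_2(\nu)<\infty$ whose transforms satisfy
$$H=\beta+h,\qquad\text{where }\beta=1-M_\lambda(\nu).\tag{2}$$

Equation (2) says that suitable dilates of $\nu$ solve Smoluchowski's coagulation equation with kernel $x^\lambda+y^\lambda$.

**Proposition 6.** *There is exactly one profile $\nu$, and $0<\beta<\min\{\lambda,1/2\}$.*

This defines the exponent in Theorem 3. To define $\ell$, extend $f$ to $[1,\infty)$ by linear interpolation. We parameterise time by a *scale* $a\ge1$, through $t(a)=\int_1^a dx/f(x)$. Smoluchowski's equation for measures $c_a$ on $\mathbb N$ then reads
$$f(a)\frac{d}{da}\sum_iF(i)c_a(i)=\sum_{i,j}f(i)\big(F(i+j)-F(i)-F(j)\big)c_a(i)c_a(j),\qquad c_1=\delta_1.\tag{3}$$
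Since the kernel grows at most linearly, there is a solution whose moments are all bounded on bounded intervals [31]. Hence (3) holds for every $F$ of polynomial growth, and $M_1(c_a)=1$.

Put $m_a=M_0(c_a)$. Let $\hat c_a$ be $a$ times the image of $c_a$ under $x\mapsto x/a$.

**Proposition 7.** *Assume* (1). *There is $\kappa\in(0,\lambda)$ such that $x^p\hat c_a(dx)\to x^p\nu(dx)$ weakly as $a\to\infty$, for every $p>\kappa$. The function*
$$b(a):=a\,m_a$$
*is regularly varying with index $\beta$. If $f(i)=i^\lambda$, then $b(a)/a^\beta$ has a positive finite limit.*

We prove Theorem 3 with $n^\beta\ell(n)=b(n)$. The reason for this normalisation is as follows. When macroscopic blocks first appear, about $b(n)$ blocks remain, and nearly all of them are tiny. Each macroscopic block then absorbs a positive fraction of these, one at a time.

A non-trivial small-size exponent for sum kernels was predicted by van Dongen and Ernst [30]. Profiles were constructed in [11, 15]. Fournier and Laurençot [16] showed that a profile has a density of order $x^{-1-\beta}$ at zero, with $\beta$ in the range above. Cañizo and Mischler [6] showed that profiles with the same $\beta$ coincide. Convergence to a profile has been published for the solvable kernels [26] and for perturbations of the constant kernel [7]. These results do not give Proposition 7, so we prove both propositions in full.

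We do not obtain a closed formula for $\beta$. We also do not decide whether $\mathcal T_\lambda$ is a self-similar fragmentation tree.

### 1.4 Structure of this paper

- Section 2 treats the kernel $x^\lambda+y^\lambda$. It introduces a local version of the exponent $\beta$ and shows that it obeys a maximum principle.
- Section 3 passes to regularly varying $f$ and completes the proofs of Propositions 6 and 7.
- Section 4 expresses the coalescent on $[n]$ exactly in terms of (3) and a monotone renewal sequence. This describes the partition when macroscopic blocks appear.
- Section 5 controls distances before and after that moment and proves the convergence in Theorem 3.
- Section 6 proves Theorem 4 and checks that the limit is a CRT.

The letter $C$ denotes constants that may change from line to line. We write $f_a(x)=f(ax)/f(a)$. We use the uniform convergence theorem, Karamata's theorem and Potter's bounds [5]. The last say that if $u$ is positive and continuous on $[1,\infty)$ and regularly varying with index $\varrho$, then for every $\zeta>0$,
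$$C^{-1}x^{\varrho-\zeta}\le u(ax)/u(a)\le Cx^{\varrho+\zeta},\qquad a,x\ge1.$$

## 2 The power kernel and its local exponent

### 2.1 Uniqueness of the profile

Let $\pi(r)=\lambda r^{-1-\lambda}/\Gamma(1-\lambda)$, so that $x^\lambda=\int_0^\infty(1-e^{-rx})\pi(r)\,dr$. Define
$$AF(q)=\int_0^\infty\big(F(q+r)-F(q)\big)\pi(r)\,dr.$$
Then $A\phi=h$ and $A(\phi H)=\lambda h+qh'$. Integration by parts gives
$$(AF)'(q)=\int_0^\infty\big(F(q+r)-F(q)-rF'(q)\big)|\pi'(r)|\,dr.\tag{4}$$

Put $w=-h/h'>0$ and $\rho=(1/h)'>0$. We call
$$R=H+wH'$$
the *local exponent* of the measure. It is unchanged when the measure is multiplied by a constant, and a dilation of the measure only rescales its argument. For every constant $\xi$,
$$\big((H-\xi)/h\big)'=\rho\,(R-\xi).\tag{5}$$
In particular, a profile has $R\equiv\beta$. We also record
$$H'=\frac{\phi'}{\phi}(1-H)+\frac{q\phi''}{\phi},\qquad R(0+)=1-\frac{M_\lambda M_2}{2M_1M_{1+\lambda}}\quad\text{if }M_2<\infty.\tag{6}$$

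**Proof of Proposition 6, except existence.**

*Step 1: the range of $\beta$.* Write (2) as $\phi-q\phi'=\phi\,(M_\lambda-h)$ and integrate against $\pi(q)\,dq$. This gives
$$(1-\lambda)M_\lambda=\iint\big(x^\lambda+y^\lambda-(x+y)^\lambda\big)y^\lambda\,\nu(dx)\nu(dy)<M_\lambda^2,$$
so $\beta<\lambda$.

By (2), $H$ decreases strictly from $1$ to $\beta$, so $\beta\ge0$. It follows that $\phi(q)=O(q^p)$ at infinity for all $p\in(\beta,\lambda)$. Hence $M_p<\infty$ and $h(q)=O(q^{p-\lambda})$ for all such $p$. Integrating (2), we obtain
$$\phi(q)=C_\nu\,q^\beta\exp\Big(-\int_q^\infty h(r)\,\frac{dr}r\Big),\qquad 0<C_\nu<\infty.\tag{7}$$

Suppose that $\beta=0$. Then $M_0<\infty$, and $\bar\phi=M_0-\phi$ tends to zero at infinity. By (2) and Hölder's inequality, $q\phi'\le M_0h\le M_0\bar\phi^{1-\lambda}(\phi')^\lambda$. Thus $-\bar\phi'/\bar\phi\le(M_0/q)^{1/(1-\lambda)}$. The right-hand side is integrable at infinity, which contradicts $\bar\phi\to0$.

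So $\beta>0$, and $\nu$ is an infinite measure. Hölder's inequality therefore gives the strict bound $M_1M_{1+\lambda}<M_\lambda M_2$, and (6) yields $\beta<1/2$.

*Step 2: two profiles have the same $\beta$.* Suppose that $\beta_1<\beta_2$. For $u\in(\beta_i,1)$, let $q_i$ solve $H_i(q_i)=u$, and set
$$k_i(u)=-q_iH_i'(q_i)=-q_ih_i'(q_i),\qquad \phi_{i,u}(r)=\phi_i(rq_i)/\phi_i(q_i).$$
By (2) and (4),
$$\frac{k_i(u)}{u-\beta_i}=\frac{\int_0^\infty\big(1+ur-\phi_{i,u}(1+r)\big)|\pi'(r)|\,dr}{\int_0^\infty\big(\phi_{i,u}(1+r)-1\big)\pi(r)\,dr}.\tag{8}$$

Assume that $k_2\le k_1$ on $(\beta_2,u]$. The functions $v_i(z)=H_i(q_ie^z)$ solve $v_i'=-k_i(v_i)$ with $v_i(0)=u$. Hence $v_2\ge v_1$ on $[0,\infty)$, and so $\phi_{2,u}\ge\phi_{1,u}$ on $[1,\infty)$. Now (8) gives
$$\frac{k_2(u)}{k_1(u)}\le\frac{u-\beta_2}{u-\beta_1}\le\frac{1-\beta_2}{1-\beta_1}<1.\tag{9}$$

The assumption holds for $u$ near $\beta_2$, because $k_2(\beta_2+)=0<k_1(\beta_2)$. By continuity, (9) then holds on all of $(\beta_2,1)$. But as $u\uparrow1$, both $k_i(u)$ and $1-u$ are asymptotic to $q_iM_{1+\lambda}(\nu_i)$. So $k_2/k_1\to1$, a contradiction.

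*Step 3: two profiles with the same $\beta$ coincide* (compare [6]). The function $\tilde\phi_2(q)=\alpha^{-\lambda}\phi_2(\alpha q)$ also satisfies $H=\beta+A\phi$. Choose $\alpha$ so that $\phi_1$ and $\tilde\phi_2$ have the same constant in (7). Put
$$d=\phi_1-\tilde\phi_2,\qquad\omega(q)=\sup_{r\ge q}r^{1-\beta}|d'(r)|<\infty.$$
For $r\ge q$ we have $|Ad(r)|\le C\omega(q)r^{\beta-\lambda}$, and then $|d(r)|\le C\omega(q)r^{2\beta-\lambda}$ by (7). Since $rd'=H_1d+\tilde\phi_2\,Ad$, we get $\omega(q)\le Cq^{\beta-\lambda}\omega(q)$.

So $d$ vanishes for large $q$, and everywhere by analyticity. Comparing derivatives at zero gives $\alpha=1$. $\square$

### 2.2 A maximum principle for the local exponent

Let $I=(0,\infty)$ or $I=[1,\infty)$. Consider measures $(c_a,a\in I)$ with $M_1(c_a)=1$, carried by $\mathbb N$ if $I=[1,\infty)$. Hats refer to the rescaled measures $\hat c_a$, so that $\hat\phi_a(y)=a\phi_a(y/a)$. We call the family a *regular solution* if
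$$a^\lambda\partial_a\phi_a=\phi_a\big(h_a-M_\lambda(c_a)\big)\tag{10}$$
and if, for some $\kappa\in(0,\lambda)$,
$$\hat\phi_a(y)\le Cy^\kappa,\qquad M_2(\hat c_a)\le C\qquad\text{for all }a\in I,\ y>0.\tag{11}$$
Equation (10) is (3) for $f(x)=x^\lambda$ and $F(x)=1-e^{-qx}$.

By (11), the measures $x^p\hat c_a(dx)$ are bounded and tight on $(0,\infty)$ for $\kappa<p<2$. So $\hat\phi_a$, $\hat h_a$ and each of their derivatives have modulus bounded above and away from zero on compact subsets of $(0,\infty)$, uniformly in $a$. These functions and $M_\lambda(c_a)$ are continuous in $a$.

We write $\partial=a\partial_a$ and often drop the index $a$. For locally Lipschitz $F$ that is $O(q^\varepsilon)$ at infinity, with $\varepsilon<\lambda-\kappa$, define
$$\mathcal LF(q)=a^{1-\lambda}\int_q^\infty\phi(r)h(r)\Big(\int_q^r\big(F(z)-F(q)\big)\rho(z)\,dz\Big)\Big(\pi(r-q)+w(q)|\pi'(r-q)|\Big)dr.$$

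**Lemma 8.** *A regular solution satisfies $\partial R=\mathcal LR$. Moreover:*

(i) *We have*
$$|\mathcal LF(q)|\le C\int_0^\infty(aq+r)^\kappa\sup_{0\le z\le r}|F(q+z/a)-F(q)|\,\pi(r)\,dr.$$

(ii) *If $F\le F(q)$ on $[q,\infty)$, then $\mathcal LF(q)\le0$.*

(iii) *For each $Y\ge1$ there are $\vartheta_Y>0$ and probability measures $j_{a,Y}$ such that, whenever $aq\le Y$ and $F\le F(q)$ on $[q,\infty)$,*
$$\mathcal LF(q)\le\vartheta_Y\int\big(F-F(q)\big)\,dj_{a,Y}.$$

**Proof.** Let a dot denote $a^\lambda\partial_a$. By (10),
$$\dot H=qh'=A(\phi H)-\lambda h,\qquad\dot h=A(\phi h)-M_\lambda h.$$
These identities may be differentiated in $q$. Indeed, $\phi$, $\phi H$ and $\phi h$ are $O(q^\kappa)$ and have bounded first and second derivatives away from zero, locally uniformly in $a$.

Fix $(a,q)$ and the constants $\xi=R(q)$ and $\gamma=H'(q)/h'(q)$. Put $E=\phi\,(H-\xi-\gamma h)$. Then $E(q)=E'(q)=0$, and by (5),
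$$E(r)=\phi(r)h(r)\int_q^r\big(R(z)-R(q)\big)\rho(z)\,dz.$$
Differentiating $R=H-hH'/h'$ shows that, at the point $q$,
$$\dot R=(1+w\,\partial_q)(\dot H-\gamma\dot h).$$
The function $\dot H-\gamma\dot h$ differs from $AE$ by a constant multiple of $h$, and $(1+w\partial_q)h=0$. Hence $\dot R(q)=AE(q)+w(q)(AE)'(q)$. By (4), this is the equation $\partial R=\mathcal LR$.

For (i), convexity of $h$ gives
$$h(r)\int_q^r\rho=1-\frac{h(r)}{h(q)}\le\min\Big\{1,\frac{r-q}{w(q)}\Big\}.$$
The product of this quantity with the last factor in $\mathcal L$ is at most $(2+\lambda)\pi(r-q)$. Now rescale and use (11).

Part (ii) is immediate. For (iii), the integrand is non-positive. We may therefore replace the last factor by $\pi(r)$ and restrict to $z\ge Y/a$. This bounds $\mathcal LF(q)$ by the integral of $F-F(q)$ against a measure that does not depend on $q$. Its total mass is
$$\int_Y^\infty\hat\phi(y)\big(1-\hat h(y)/\hat h(Y)\big)\pi(y)\,dy,$$
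which is bounded away from zero uniformly in $a$. $\square$

**Lemma 9.** *For a regular solution, $R_a(q)$ is bounded on $I\times(0,\infty)$.*

**Proof.** *Case $aq\le1$.* For $y\le1$ we have
$$\hat\phi(y)\ge y\hat\phi(1),\qquad\hat\phi-y\hat\phi'\le Cy^2,\qquad|\hat\phi''|\le C.$$
So $|\hat H'|\le C$ by (6). Also $\hat w\le M_\lambda(\hat c_a)/|\hat h'(1)|\le C$.

*Case $aq\ge1$ and $a_0:=1/q\in I$.* Since $\partial H=a^{1-\lambda}qh'\le0$, we have
$$\phi_a(rq)/\phi_a(q)\le\phi_{a_0}(rq)/\phi_{a_0}(q)\le Cr^\kappa,\qquad r\ge1.\tag{12}$$
For $L\ge1$ and $z>0$ we have $z^{1+\lambda}e^{-z}\le Lze^{-z}+Ce^{-L/2}(1-e^{-z})$. Take $z=qx$ and $L=2\log(e/H(q))$, and integrate against $c_a$. This gives $q^{1+\lambda}|h'|\le C\phi H\log(e/H)$. Therefore
$$\partial\log\log(e/H)\le Ca^{1-\lambda}q^{-\lambda}\phi_a(q)\le C(aq)^{\kappa-\lambda}.$$
Integrating from $a_0$, we find $H_a(q)\ge1/C$.

Let $\tilde c$ be the measure with transform $\tilde\phi(r)=\phi_a(rq)/\phi_a(q)$, so that $R_a(q)=\tilde R(1)$. Fix $p\in(\kappa,\lambda)$. By (12), $\int\min\{x,1\}^p\,\tilde c(dx)\le C$. So $\tilde h(1)$ and $|\tilde H'(1)|$ are bounded. Hölder's inequality gives
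$$1/C\le H_a(q)=\int xe^{-x}\,\tilde c(dx)\le C|\tilde h'(1)|^{(1-p)/(1+\lambda-p)}.$$
Thus $\tilde w(1)$ is bounded as well.

*Case $I=[1,\infty)$ and $q>1$.* By (6) and Hölder's inequality,
$$h\le|h'|^{\frac\lambda{1+\lambda}}M_0^{\frac1{1+\lambda}},\qquad\phi|H'|\le\int x(1+qx)e^{-qx}c_a(dx)\le C|h'|^{\frac1{1+\lambda}}M_0^{\frac\lambda{1+\lambda}}.$$
So $w|H'|\le CM_0/\phi(q)$. This is bounded because $c_a$ is carried by $\mathbb N$. $\square$

The next proof is a form of Harris's argument, which combines a Lyapunov function with a minorisation; compare [21].

**Proposition 10.** *Fix $\varepsilon\in(0,\lambda-\kappa)$ and let $V(q)=(1+aq)^\varepsilon$. For a regular solution there are $\delta>0$ and $C$ such that*
$$|R_a(q_1)-R_a(q_2)|\le C(a_0/a)^\delta\big(V(q_1)+V(q_2)\big)$$
*for all $a_0\le a$ in $I$ and all $q_1,q_2>0$.*

**Proof.** Lemma 8(i) gives $\mathcal LV\le C(1+aq)^{\kappa+\varepsilon-\lambda}\le C$. Also $\partial V\ge\varepsilon(V-1)$. So $(\mathcal L-\partial)V\le C_1-\varepsilon V$ for some $C_1$. Choose $Y$, $B$ and $\delta$, in this order, so that
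$$\tfrac\varepsilon2(1+Y)^\varepsilon>2C_1+1,\qquad B\vartheta_Y>2C_1+1,\qquad\delta\le\min\{\varepsilon/2,1/B\}.$$

Let $D>\sup|R|$ and $\zeta>0$. Put
$$\eta=D(a_0/a)^\delta,\qquad W=\eta V+\zeta/q,\qquad F^+=R-W,\qquad F^-=R+W.$$
By Lemma 8(ii), applied to $\zeta/q$, we have $(\mathcal L-\partial)W\le\eta\,(C_1-\varepsilon V/2)$.

We claim that $\Phi:=F^+(q_1)-F^-(q_2)-B\eta$ is always negative. It is negative at $a=a_0$. It is also negative when $q_1$ or $q_2$ is near $0$ or $\infty$, uniformly for bounded $a$. If the claim fails, there is therefore a first $a$ at which $\Phi$ vanishes at some $(q_1,q_2)$. Then $q_1$ maximises $F^+$, $q_2$ minimises $F^-$, and
$$0\le\partial\Phi\le\mathcal LF^+(q_1)-\mathcal LF^-(q_2)+\eta\Big(2C_1+1-\tfrac\varepsilon2\big(V(q_1)+V(q_2)\big)\Big).$$
The first two terms are non-positive, so $aq_1\le Y$ and $aq_2\le Y$. By Lemma 8(iii), their sum is then at most
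$$\vartheta_Y\int(F^+-F^--B\eta)\,dj_{a,Y}\le-\vartheta_YB\eta.$$
This contradicts the choice of $B$ and proves the claim. Now let $\zeta\downarrow0$. $\square$

**Corollary 11.**

(i) *For a regular solution on $(0,\infty)$, every $\hat c_a$ is a profile.*

(ii) *For a regular solution on $[1,\infty)$, there are $\xi\in\mathbb R$ and $\delta'>0$ with $R_a(0+)=\xi+O(a^{-\delta'})$.*

**Proof.** (i) Letting $a_0\downarrow0$ shows that $R_a$ equals a constant $\xi$. By (5), $H_a=\xi+\gamma h_a$ for some constant $\gamma$. Here $\xi=H_a(\infty)\le\kappa$ by (11), and $H_a(0+)=1$, so $\gamma>0$. A dilation that preserves $M_1$ turns $\gamma$ into $1$.

So a profile exists, and it is unique by Section 2.1. If $U$ is its transform, then $\phi_a(q)=U(\alpha q)/\alpha$ for some $\alpha=\alpha(a)$. Substitution in (10) gives $\alpha'=(\alpha/a)^\lambda$, so $\alpha^{1-\lambda}-a^{1-\lambda}$ is constant. Since $\alpha\le Ca$ by (11), this constant is zero.

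(ii) The functions $y\mapsto R_a(y/a)$ are uniformly bounded, and uniformly Lipschitz on $[1,3]$. For $1\le aq\le2$, Lemma 8(i) and Proposition 10 therefore give
$$|\partial R_a(q)|\le C\int_0^\infty(2+r)^\kappa\min\{r,a^{-\delta}(3+r)^\varepsilon\}\,\pi(r)\,dr\le Ca^{-\delta'},\qquad\delta'=\delta(1-\lambda).$$
Using Proposition 10 again, we get $|R_{a'}(0+)-R_a(0+)|\le Ca^{-\delta'}$ for $a\le a'\le2a$. Now sum over dyadic scales. $\square$

## 3 Regularly varying kernels, proof of Propositions 6 and 7

From now on, $f$ satisfies (1) and $(c_a,a\ge1)$ is the solution of (3).

**Lemma 12.** *There is $\kappa\in(0,\lambda)$ such that $\hat\phi_a(y)\le Cy^\kappa$ for all $a\ge1$ and $y>0$, and $\sup_aM_p(\hat c_a)<\infty$ for all $p>\kappa$.*

**Proof.** *Large sizes.* Let $p\ge2$ be an integer and $\lambda<\lambda'<1$. Then $f_a(x)\le C(1+x^{\lambda'})$. Apply (3), and Jensen's inequality for the probability measure $x\hat c_a(dx)$. For $M=M_p(\hat c_a)$ we obtain
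$$\partial M=-(p-1)M+\sum_{j=1}^{p-1}\binom pjM_{p-j}(\hat c_a)\int f_a(x)x^j\,\hat c_a(dx)\le-(p-1)M+C(1+M)^{\frac{p-2+\lambda'}{p-1}}.$$
So $M$ is bounded.

*Tightness of the mass.* Let $\lambda<p<1$, and define $z=z(a)\ge1$ by $M_p(c_a)=2z^{p-1}$. Sizes above $z$ contribute at most half of $M_p(c_a)$. For $i\le j\le z$, Potter's bounds give
$$\big(i^p+j^p-(i+j)^p\big)\big(f(i)+f(j)\big)\ge(2-2^p)\,i^pf(j)\ge C^{-1}i^pj^pz^{-p}f(z).$$
Hence (3) yields $z'/f(z)\ge1/(Cf(a))$, and so $t(z)\ge t(a)/C$. As $t$ is regularly varying with index $1-\lambda$, we get $z\ge a/C$. Thus $M_p(\hat c_a)$ is bounded, and the measures $x\hat c_a(dx)$ are tight on $(0,\infty)$.

*Small sizes.* Fix $q$, and put $u(i)=1-e^{-qi}$ and $\psi=\sum_if(i)u(i)c_a(i)$. In the time variable $t=t(a)$, equation (3) gives $\partial_t\phi=-\phi\psi$. Since $f$ increases and $u(i+j)=u(i)+u(j)-u(i)u(j)$, the function $F=fu$ satisfies
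$$F(i)+F(j)-F(i+j)\le u(i)u(j)\big(f(i)+f(j)-f(i+j)\big).$$
So $\partial_t\psi\ge-\theta\psi^2$ for any upper bound $\theta$ of the numbers
$$\Big(1-\frac{f(i+j)-f(j)}{f(i)}\Big)\cdot\frac{f(i)+f(j)}{2f(j)},\qquad i\le j.$$
The first factor is less than $1$, and the second lies in $(0,1]$. For large $j$, the first stays away from $1$ when $i\ge j/2$, and the second when $i\le j/2$. We can therefore take $\theta\in(1-\lambda,1)$. Fix $\kappa$ with $1-(1-\lambda)/\theta<\kappa<\lambda$.

Let $a_0=\max\{1,1/q\}$ and $t_0=t(a_0)$. Then $\phi_{a_0}(q)\le1/a_0$. By tightness, the value $\psi_0$ of $\psi$ at $a_0$ satisfies $\psi_0\ge f(a_0)/(Ca_0)\ge1/(C(1+t_0))$. For $a\ge a_0$, integration and Potter's bounds give
$$\phi_a(q)\le\frac{\big(1+\theta\psi_0(t-t_0)\big)^{-1/\theta}}{a_0}\le\frac C{a_0}\Big(\frac{1+t}{1+t_0}\Big)^{-1/\theta}\le\frac C{a_0}\Big(\frac a{a_0}\Big)^{\kappa-1}\le Ca^{\kappa-1}q^\kappa.$$
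For $a<a_0$ we have $\phi_a(q)\le q\le a^{\kappa-1}q^\kappa$. This proves the bound on $\hat\phi_a$. That bound controls the moments of order $p\in(\kappa,1)$, and the remaining orders follow by interpolation. $\square$

**Proof of Propositions 6 and 7.** For real $N\to\infty$, let $c^N_a$ be $N$ times the image of $c_{Na}$ under $x\mapsto x/N$. Its transform satisfies
$$f_N(a)\,\partial_a\phi^N_a(q)=-\phi^N_a(q)\int f_N(x)(1-e^{-qx})\,c^N_a(dx).$$
By Lemma 12 and Potter's bounds, these transforms are locally Lipschitz in $(a,q)\in(0,\infty)^2$, uniformly in $N$. So every sequence of values of $N$ has a subsequence along which they converge. By Lemma 12 again, $x^pc_a^N(dx)$ then converges weakly for all $a>0$ and $p>\kappa$.

Now $f_N(x)\to x^\lambda$ locally uniformly, and $f_N(x)\le C(x^p+x)$ for $p\in(\kappa,\lambda)$. We may therefore pass to the limit in the integrated equation. The limit is a regular solution on $(0,\infty)$. By Corollary 11(i) a profile exists, which completes Proposition 6. As $c^N_1=\hat c_N$, the same corollary gives $x^p\hat c_N\to x^p\nu$.

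Taking $F=1$ in (3), we get
$$\partial\log m_a=-\int f_a\,d\hat c_a\longrightarrow-M_\lambda(\nu)=\beta-1.$$
So $m_a$ is regularly varying with index $\beta-1$.

Finally, let $f(i)=i^\lambda$, so that $(c_a,a\ge1)$ is itself a regular solution. We have $\partial\log m_a=-a^{1-\lambda}M_\lambda$ and $\partial M_2=2a^{1-\lambda}M_{1+\lambda}$. By (6),
$$\partial\log m_a=\big(R_a(0+)-1\big)\,\partial\log M_2(c_a).$$
The last factor is bounded. By Corollary 11(ii), $m_aM_2(c_a)^{1-\xi}$ has a positive finite limit. Since $M_2(c_a)\sim aM_2(\nu)$, we conclude that $\xi=\beta$ and that $m_a/a^{\beta-1}$ has a positive finite limit. $\square$

## 4 Renewal structure of the finite coalescent

### 4.1 An exact product formula

The hierarchy depends only on the jump chain, so we may change the clock. Let each block of size $i$ *ring* at rate $f(i)$. When it rings, it merges with a uniformly chosen other block, if there is one. The jump chain is that of Definition 1.

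By *stage $a$* we mean the time
$$s(a)=\int_1^am_x\,\frac{dx}{f(x)}$$
on this clock. By (3), the probability measures $p_a=c_a/m_a$ satisfy
$$\frac{d}{ds}p(i)=\sum_{j<i}f(j)p(j)p(i-j)-f(i)p(i).\tag{13}$$

This change of variables is classical for Smoluchowski's equation; see [25]. It also puts the finite system into product form. On the original clock, Gibbs distributions occur for a different class of kernels [18].

**Lemma 13.** *List the blocks at stage $a$ in uniformly random order. For $k\ge2$ and $n_1+\cdots+n_k=n$, the list of sizes is $(n_1,\ldots,n_k)$ with probability $\frac nk\prod_ip_a(n_i)$.*

**Proof.** We claim that each partition of $[n]$ with these block sizes has probability
$$\frac{(k-1)!}{(n-1)!}\prod_{i=1}^kn_i!\,p_a(n_i).$$
This holds at $a=1$. The partition is left at rate $\sum_if(n_i)$. It is entered at rate $f(j)/k$ for each of the $\binom{n_i}j$ ways to split its $i$th block into a ringing part of size $j$ and a partner. By (13), the expression above therefore solves the forward equations for the states with $k\ge2$, which form a closed system.

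Multiplying by $n!/(k!\prod_in_i!)$ gives the result. $\square$

Define the renewal sequence $G_a(j)=\sum_{k\ge0}p_a^{*k}(j)$ and its normalisation $g_a=G_a/m_a$. Then
$$\sum_{j\ge0}g_a(j)e^{-qj}=1/\phi_a(q).\tag{14}$$

**Lemma 14.** *The sequence $g_a$ is non-increasing, and for every $\beta'\in(0,\beta)$,*
$$1\le g_a(j)\le C\max\{1,a/(j+1)\}^{1-\beta'}.$$
*As $a\to\infty$, $g_a(\lfloor ax\rfloor)\to g(x)$ at the continuity points of a non-increasing function $g$ on $(0,\infty)$. This function depends only on $\lambda$, and $g(\infty)=1$.*

**Proof.** We use a coalescence process on a line that preserves the renewal property, in the spirit of [10, 12]. Start from the points $0,1,2,\ldots$, and delete each point $j\ge1$ at rate $f(d)$, where $d$ is its distance to the nearest surviving point on its left.

By (13) and the forward equations, the first $k$ gaps at time $s(a)$ are $n_1,\ldots,n_k$ with probability $\prod_ip_a(n_i)$. So $G_a(j)$ is the probability that $j$ survives. In particular, it is non-increasing in $a$.

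Now make the point $1$ permanent too. Since $f$ increases, we can couple the two systems so that the modified one always contains the original one. This gives $G_a(j-1)\ge G_a(j)$. Since $\phi_a'(0)=1$, equation (14) gives $g_a(\infty)=1$.

Let $J=j+1$. If $J\ge a$, then monotonicity, (14) and concavity of $\hat\phi_a$ give
$$Jg_a(j)/e\le1/\phi_a(1/J)\le J/\hat\phi_a(1),$$
so $g_a(j)\le C$. If $J<a$, then
$$g_a(j)\le G_J(j)/m_a\le Cm_J/m_a\le C(a/J)^{1-\beta'}.$$

By Helly's theorem, $g_a(\lfloor a\,\cdot\rfloor)$ has subsequential limits. By dominated convergence, (14) and Proposition 7, each has Laplace transform $1/U$, where $U$ is the transform of $\nu$. This determines $g$, and $U'(0)=1$ gives $g(\infty)=1$. $\square$

Let $X_a$ be the size of the block containing $1$ at stage $a$. Summing in Lemma 13, we get
$$\mathbb P(X_a=j)=j\,c_a(j)\,g_a(n-j),\qquad j<n.$$
Since $g_a\ge1$, the variable $X_a$ is stochastically smaller than one with law $jc_a(j)$. Lemmas 12 and 14 now give, uniformly in $n$ and for every $r\ge1$,
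$$\|X_a\|_r\le C_ra,\qquad\mathbb P(X_a=j)\le Cjc_a(j)\quad\text{for }a\le n,\ j\le n/2.\tag{15}$$

### 4.2 The appearance of macroscopic blocks

Let $S^\downarrow$ be the compact space of non-increasing non-negative sequences with sum at most one, with the product topology. Fix $p\in(\kappa,\lambda)$ for the rest of the paper.

**Proposition 15.** *Let $\varepsilon\in(0,1]$. Denote by $k$ the number of blocks at stage $\varepsilon n$, and by $\mathbf x\in S^\downarrow$ their sizes divided by $n$.*

(i) *All moments of $k/b(n)$, and $\mathbb E\sum_ix_i^p$, are bounded as $n\to\infty$.*

(ii) *All subsequential limit laws of $(k/b(n),\mathbf x)$ have the same restriction $Q_\varepsilon$ to $(0,\infty)\times S^\downarrow$. It depends only on $\lambda$ and $\varepsilon$.*

(iii) *The total mass $|Q_\varepsilon|$ tends to $1$ as $\varepsilon\downarrow0$.*

**Proof.** By (15) and Lemma 12,
$$\mathbb E\sum_ix_i^p=\mathbb E(X_{\varepsilon n}/n)^{p-1}\le2+C\varepsilon^{p-1}.$$

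For the rest we compute moments. For $j\ge0$ and integers $r_1,\ldots,r_j\ge2$, let
$$F(\mathbf x)=\sum_{l_1,\ldots,l_j\text{ distinct}}x_{l_1}^{r_1}\cdots x_{l_j}^{r_j},$$
with $F=1$ if $j=0$. These functions are continuous and span a dense subspace of $C(S^\downarrow)$ [23].

Put $a=\varepsilon n$, let $r>1/\beta$ be an integer, and set $d=j+r$. Use Lemma 13 and the identity $\sum_i\binom{i+d-1}{i}p_a^{*i}=G_a^{*d}$. We obtain
$$\mathbb E\big[k(k+1)\cdots(k+r-1)F(\mathbf x)\big]=n\,(d-1)!\sum_{n_1,\ldots,n_j}\prod_{i=1}^j\Big(\frac{n_i}n\Big)^{r_i}p_a(n_i)\;G_a^{*d}\Big(n-\sum_in_i\Big)+O(n).\tag{16}$$
The error term accounts for $k=1$ on both sides.

Write $g^{(\varepsilon)}(x)=g(x/\varepsilon)$ for $x>0$, and $g^{(\varepsilon)}(x)=0$ otherwise. By Lemma 14, $g_a(\lfloor n\,\cdot\rfloor)\to g^{(\varepsilon)}$ in $L^u[0,2]$ for every $u<1/(1-\beta)$. This includes $u=d/(d-1)$.

For this $u$, Young's inequality bounds the supremum norm of a $d$-fold convolution by the product of the $L^u$ norms, both on the lattice and on the line. Approximating $g^{(\varepsilon)}$ by continuous functions, we deduce that
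$$n^{1-d}g_a^{*d}(\lfloor nx\rfloor)\longrightarrow(g^{(\varepsilon)})^{*d}(x)\qquad\text{uniformly in }x\le1,$$
with a continuous limit.

Let $Z=k/(nm_a)$, and let $\nu_\varepsilon$ be $1/\varepsilon$ times the image of $\nu$ under $x\mapsto\varepsilon x$. Divide (16) by $(nm_a)^r$, which grows faster than $n$. By Proposition 7,
$$\mathbb E[Z^rF(\mathbf x)]\longrightarrow(d-1)!\int\prod_{i=1}^jx_i^{r_i}\nu_\varepsilon(dx_i)\;(g^{(\varepsilon)})^{*d}\Big(1-\sum_ix_i\Big).\tag{17}$$
Since $k/b(n)=Zm_a/m_n$ and $m_a/m_n\to\varepsilon^{\beta-1}$, part (i) follows.

We have $g^{(\varepsilon)}(x)\le Cx^{\beta'-1}$ on $(0,1]$. So for $F=1$ the limit in (17) is at most $C^rr!$, and the moment problem is determinate. Fix an integer $r_0>1/\beta$. Then (17) determines every limit law of $(Z,\mathbf x)$ after weighting by $Z^{r_0}$. This proves (ii).

As $\varepsilon\downarrow0$, we have $g^{(\varepsilon)}\downarrow1$ on $(0,\infty)$. So the limit of $\mathbb E[Z^r]$ tends to $1$ for each $r\ge r_0$. Under the limit laws we thus have $\mathbb E[Z^{r_0}]\to1$ and $\mathbb E[Z^{r_0}(Z-1)^2]\to0$. For every $\zeta>0$ it follows that $\mathbb E[Z^{r_0};|Z-1|\le\zeta]\to1$. Hence $Z\to1$ in probability, which gives (iii). $\square$

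## 5 Scaling limits, proof of Theorem 3

### 5.1 Distances created by macroscopic blocks

The coupling in the next proof uses the distance $\sum_i|x_i^\lambda-\tilde x_i^\lambda|$ of Fournier and Löcherbach [17]. We must also follow marked blocks and count their mergers.

**Lemma 16.** *Along a sequence $n\to\infty$, let $\Pi_n$ be a deterministic partition of $[n]$ with $k_n$ blocks and ranked frequencies $\mathbf x^n$. Assume that*
$$k_n/b(n)\to v<\infty,\qquad\mathbf x^n\to\mathbf x\text{ in }S^\downarrow,\qquad\sup_n\sum_i(x_i^n)^p<\infty.$$
*Run the coalescent from $\Pi_n$ and form its tree, whose leaves are the blocks of $\Pi_n$. Mark the leaves that contain $r$ independent uniform labels. Then the matrix of distances between the root and the marked leaves, divided by $b(n)$, converges in law. The limit depends only on $\lambda$, $v$, $\mathbf x$ and $r$.*

**Proof.** The rescaled matrices are bounded. It therefore suffices to couple any two such sequences with the same $(v,\mathbf x)$, possibly with different $f$, so that their matrices differ by $o(1)$ in probability. Tildes refer to the second system. We use the clock on which frequencies $x,y$ merge at rate $f_n(x)+f_n(y)$.

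*Coupling the masses.* Place the blocks of each system in slots $1,2,\ldots$, initially in ranked order. Slot $i$ holds masses $x_i$ and $\tilde x_i$, either of which may be zero. Put
$$z_i=\max\{x_i,\tilde x_i\}^\lambda,\qquad\Delta_i=|x_i^\lambda-\tilde x_i^\lambda|,\qquad\Delta=\sum_i\Delta_i.$$
Mergers decrease $\sum x_i^p$ and $\sum\tilde x_i^p$. So $\sum_iz_i\le L$ at all times, for a constant $L$. Also $\sup_{1/n\le x\le1}x^{-p}|f_n(x)-x^\lambda|\to0$. Hence, with $f_n(0)=0$, the sum of $|f_n(x_i)-x_i^\lambda|$ over all slots of both systems is always at most a deterministic $\eta=o(1)$.

Let $K_{ij}$ and $\tilde K_{ij}$ be the merger rates of slots $i$ and $j$, which vanish if one of the two masses is zero. Perform the merger jointly at the smaller rate, and in one system alone at the excess rate. Always put the merged block in the slot with the larger $z$, breaking ties by index.

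A joint merger does not increase $\Delta$, because $(x+y)^\lambda$ is $1$-Lipschitz in each of $x^\lambda$ and $y^\lambda$. A lone merger increases $\Delta$ by at most $2\min\{z_i,z_j\}$.

For the exact power kernel we would have
$$|K_{ij}-\tilde K_{ij}|\min\{z_i,z_j\}\le2(\Delta_iz_j+\Delta_jz_i).$$
Indeed, if all four masses are positive, then $|K_{ij}-\tilde K_{ij}|\le\Delta_i+\Delta_j$. If a mass in slot $j$ vanishes, then $\Delta_j=z_j$ and the left-hand side is at most $2z_iz_j$. Allowing for the error in the rates, we get
$$\sum_{i<j}|K_{ij}-\tilde K_{ij}|\min\{z_i,z_j\}\le2L(\Delta+\eta).\tag{18}$$
So $e^{-4Lt}(\Delta(t)+\eta)$ is a supermartingale. The hypotheses give $\Delta(0)\to0$. Hence $\sup_{t\le T}\Delta(t)\to0$ in probability, for every $T$.

*Coupling the marks.* With probability $1-o(1)$ we can start each mark in the same slot in both systems. With probability at least $1-rL\gamma^{1-\lambda}$, all these slots have $z\ge\gamma^\lambda$.

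A mark can then change slot in only one system only through a lone merger with $\min\{z_i,z_j\}\ge\gamma^\lambda$. By (18), the expected number of such mergers before time $T$ tends to zero. Since $\gamma>0$ is arbitrary, with probability $1-o(1)$ the marks occupy the same slots in both systems up to time $T$. In particular they meet at the same times.

*Counting mergers.* Let $k(t)$ be the number of blocks and $\sigma(t)=\sum_if_n(x_i(t))$. By Potter's bounds, $1/C\le\sigma\le L+\eta$. Mergers occur at total rate $(k-1)\sigma$, and a block of frequency $x$ merges at rate $(k-2)f_n(x)+\sigma$.

The compensated counting processes have variance at most $k(0)=O(b(n))$. By Doob's inequality and Gronwall's lemma,
$$\frac{k(t)}{b(n)}=v\exp\Big(-\int_0^t\sigma\Big)+o(1),$$
uniformly on $[0,T]$ in probability. In the same sense, if a marked block has frequency $x(u)$ at time $u$, its number of mergers up to time $t$, divided by $b(n)$, is
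$$v\int_0^tx(u)^\lambda\exp\Big(-\int_0^u\sigma\Big)du+o(1).$$
Since $|\sigma-\tilde\sigma|\le\Delta+\eta$, these counts agree in the two systems up to $o(1)$.

The distance between two marked leaves is the sum of their counts at their meeting time. The distance to the root is the total count plus one. Mergers after time $T$ change each distance by at most $2(k(T)-1)$, and $\mathbb E[k(T)-1]\le k(0)e^{-T/C}$. Let $T\to\infty$ to conclude. $\square$

### 5.2 Heights of small blocks

We return to the ringing clock. Call a block *active* if it disappears by ringing, and *passive* if it disappears by being chosen as a partner.

Passive blocks are few. When there are $k$ blocks, the block of a given label is the next partner with conditional probability at most $1/(k-1)$. So the number $P$ of passive blocks containing this label satisfies $\mathbb E[2^P]\le\prod_{k=2}^n\frac k{k-1}=n$. By Markov's inequality and a union bound,
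$$\mathbb P(\text{some label lies in more than }3\log_2n\text{ passive blocks})\le1/n.\tag{19}$$

**Lemma 17.** *Let $N(x)$ be the number of active blocks of size at most $x$ that contain $1$. For every $r\ge1$, we have $\|N(x)\|_r\le C_rb(x)$ uniformly in $1\le x\le n$.*

**Proof.** The rings counted by $N(x)$ up to stage $n$ have compensator at most
$$\Lambda=\int_1^nf(\min\{X_a,x\})\,m_a\,\frac{da}{f(a)}.$$
By (15) and Potter's bounds, $\|f(X_a)\|_r\le C_rf(a)$. Since $0<\beta<\lambda$, Minkowski's inequality and Karamata's theorem give
$$\|\Lambda\|_r\le C_r\int_1^xm_a\,da+f(x)\int_x^\infty m_a\,\frac{da}{f(a)}\le C_rb(x).$$
The number of these rings is a unit-rate Poisson process $\mathcal P$ evaluated at the compensator. As $\sup_u\mathcal P(u)/(1+u)$ has all moments, its $L^r$ norm is at most $C_r\|1+\Lambda\|_{2r}\le C_rb(x)$.

Let $k$ be the number of blocks at stage $n$. Any block sizes $n_i$ with sum $n$ satisfy $\sum_if(n_i)\ge f(n)/C$. So each of the remaining $k-1$ mergers contributes to $N(x)$ with conditional probability at most $Cf(x)/f(n)$. By binomial domination and Proposition 15(i), their total contribution has $L^r$ norm at most
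$$C_r\big(1+b(n)f(x)/f(n)\big).$$
This is at most $C_rb(x)$, because $b/f$ is regularly varying with negative index. $\square$

The *height* of a block is its largest distance to a leaf that it contains.

**Lemma 18.** *For $\beta'\in(0,\beta)$ there is $C$ such that, for all $\gamma\in(0,1/2]$,*
$$\limsup_{n\to\infty}\mathbb P\big(\text{some block of size at most }\gamma n\text{ has height above }C\gamma^{\beta'}b(n)\big)\le C\gamma.$$

**Proof.** For $1\le2^j\le\gamma n$, put $z_j=(2^j/n)^{\beta'}b(n)$. Suppose that some label lies in more than $z_j$ active blocks with sizes in $[2^j,2^{j+1})$. Then so does every label in the smallest of these blocks, and there are at least $2^j$ such labels.

By exchangeability, Lemma 17 and Potter's bounds, this has probability at most
$$\frac n{2^j}\,\mathbb P\big(N(2^{j+1})>z_j\big)\le C_r\frac n{2^j}\Big(\frac{b(2^j)}{z_j}\Big)^r\le C\,\frac{2^j}n,$$
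provided $r$ is large enough. These probabilities sum to at most $C\gamma$, and $\sum_jz_j\le C\gamma^{\beta'}b(n)$. Passive blocks contribute $o(b(n))$ by (19). $\square$

### 5.3 Proof of Theorem 3

*Step 1: reduced trees.* Sample $r$ independent uniform leaves of $T_n$. Let $D_n$ be the matrix of distances between these leaves and the root in $T_n/b(n)$. Let $D_n^\varepsilon$ be the matrix obtained when each sampled leaf is replaced by its block at stage $\varepsilon n$.

By exchangeability and (15), some block at that stage is larger than $\gamma n$ with probability at most
$$\gamma^{-1}\mathbb P(X_{\varepsilon n}>\gamma n)\le C\varepsilon/\gamma^2.$$
Take $\gamma=\varepsilon^{1/3}$ and apply Lemma 18. This gives
$$\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\mathbb P(|D_n-D_n^\varepsilon|>\zeta)=0\qquad\text{for every }\zeta>0.\tag{20}$$

For fixed $\varepsilon$, the triple $(k/b(n),\mathbf x,\sum_ix_i^p)$ of Proposition 15 is tight, and hence so is $D_n^\varepsilon$. Along any subsequence on which the triple converges, we apply Skorokhod's representation, the Markov property and Lemma 16.

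It follows that every subsequential limit law of $D_n^\varepsilon$ dominates one and the same measure, namely the mixture under $Q_\varepsilon$ of the limits in Lemma 16. Any two such limit laws, even for different $f$, are thus within total variation distance $1-|Q_\varepsilon|$. By (20) and Proposition 15(iii), $D_n$ converges in law to a limit that depends only on $\lambda$ and $r$.

Let $T_{n,r}$ be the subtree spanned by the root and the sample, with the empirical measure of the sample. It is a continuous function of the distance matrix. So $T_{n,r}/b(n)$ converges in law for the Gromov–Hausdorff–Prokhorov distance $d_{\rm GHP}$.

*Step 2: the whole tree.* The minimal blocks of size greater than $\gamma n$ are disjoint, so there are at most $1/\gamma$ of them. With probability at least $1-\gamma^{-1}(1-\gamma)^r$, each contains a sampled label. In that case $T_{n,r}$ contains every block of size greater than $\gamma n$. By Lemma 18, the Hausdorff distance satisfies
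$$\lim_{r\to\infty}\limsup_{n\to\infty}\mathbb P\big(d_{\rm H}(T_{n,r},T_n)>\zeta b(n)\big)=0\qquad\text{for every }\zeta>0.\tag{21}$$

Together with Step 1, this shows that the number of sets of diameter $\zeta$ needed to cover $T_n/b(n)$ is tight, for each $\zeta$. On a space covered by $M$ such sets, the empirical measure of $r$ independent points has expected Prokhorov distance at most $\zeta+\sqrt{M/r}$ from their law. Hence (21) also holds for the distance $d_{\rm GHP}$ between the rescaled trees.

The space of compact rooted measured $\mathbb R$-trees is complete and separable under $d_{\rm GHP}$; see [1, 27]. By Step 1, the laws of $T_n/b(n)$ therefore form a Cauchy sequence. Their limit $(\mathcal T_\lambda,\mu)$ depends only on $\lambda$. The statements about the normalisation follow from Proposition 7. We check at the end of the next section that the limit is a CRT. $\square$

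## 6 Dimension of the limit, proof of Theorem 4

By Theorem 3 we may take $f(i)=i^\lambda$, so that $b(x)$ is comparable to $x^\beta$ on $[1,\infty)$. We use the fact that convergence in law for $d_{\rm GHP}$ implies joint convergence with finitely many points sampled from the measures [27, Proposition 10].

**Upper bound.** Fix $\beta'\in(0,\beta)$ and a small $\gamma>0$. The blocks of size greater than $\gamma n$ form a subtree.

By exchangeability and Lemma 17, the expected number of active blocks with size in $[2^j,2^{j+1})$ is at most $Cn2^{j(\beta-1)}$. So the subtree contains at most $Cn^\beta\gamma^{\beta-1}$ active blocks on average. By (19), with high probability it contains at most $3\gamma^{-1}\log_2n$ passive blocks.

Its rescaled length is therefore at most $\gamma^{\beta'-1}$, with probability at least $1-C\gamma^{\beta-\beta'}-o(1)$. It can then be covered by $C/\gamma$ balls of radius $\gamma^{\beta'}$. By Lemma 18, enlarging the radii to $C\gamma^{\beta'}$ covers the whole tree, outside an event of probability $C\gamma+o(1)$.

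Being covered by a given number of closed balls of a given radius is a closed condition. Hence $\mathcal T_\lambda$ has such a cover with probability at least $1-C\gamma^{\beta-\beta'}$. By the Borel–Cantelli lemma along $\gamma=2^{-i}$, its upper Minkowski dimension is at most $1/\beta'$. Now let $\beta'\uparrow\beta$.

**Lower bound.** Fix $\zeta\in(0,1)$ and a small $\gamma>0$, and put $a=\gamma n$. By (15) and the bound on $M_\lambda(\hat c_{a/2})$,
$$\mathbb P(X_{a/2}\le\gamma^\zeta a)\le C\gamma^{\zeta(1-\lambda)},\qquad\mathbb P(X_a>\gamma^{-\zeta}a)\le C\gamma^\zeta.$$

We have $s(a)-s(a/2)\ge a^{\beta-\lambda}/C$. Given $X_{a/2}>\gamma^\zeta a$, the number of rings of the block of $1$ between these two stages thus dominates a Poisson variable with mean $\gamma^{\beta+\zeta\lambda}n^\beta/C$. If $X_a<n$, every such ring is a merger.

A ball around leaf $1$ whose radius is less than this number of mergers contains only leaves from the block of $1$ at stage $a$. The mass of an open ball is lower semicontinuous under pointed convergence. So a point $\Sigma$ sampled from $\mu$ satisfies
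$$\mathbb P\Big(\mu\big(B(\Sigma,\gamma^{\beta+\zeta\lambda}/C)\big)>\gamma^{1-\zeta}\Big)\le C\gamma^{\zeta(1-\lambda)}.$$
Apply the Borel–Cantelli lemma along $\gamma=2^{-i}$, and then let $\zeta\downarrow0$. Almost surely,
$$\liminf_{u\downarrow0}\frac{\log\mu(B(x,u))}{\log u}\ge\frac1\beta\qquad\text{for }\mu\text{-almost every }x.$$
By the mass distribution principle [13], $\mu$ vanishes on every set of Hausdorff dimension less than $1/\beta$. This proves Theorem 4. $\square$

**The limit is a CRT.** The non-leaves of a compact $\mathbb R$-tree lie in a countable union of segments, which has dimension at most $1<1/\beta$. So $\mu$ is diffuse and carried by the leaves.

By (21), the subtree spanned by the root and an infinite sample from $\mu$ is dense in $\mathcal T_\lambda$. Hence every non-leaf has a point of the support of $\mu$ strictly above it, and the subtree above it has positive mass. This completes the proof of Theorem 3. $\square$
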